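\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\X}{\mathcal X}
\newcommand{\p}{\partial}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\ob}{\omega^{\rm b}}
\newcommand{\vb}{v^{\rm b}}
\newcommand{\oin}{\omega^{\rm in}}
\newcommand{\oout}{\omega^{\rm out}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Generic loss of regularity for 2D Euler]{Generic supercritical solutions of the 2D Euler equations instantly lose all but logarithmic regularity, everywhere}
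\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<\beta<1$. We prove that a Baire generic initial vorticity in $H^\beta$, on the plane or on the torus, generates a unique solution of the 2D incompressible Euler equations, and that at every time $t\neq0$ its vorticity has no Sobolev regularity of positive order in any open set. More precisely, its local $L^1$ modulus of continuity is not $O(|\log r|^{-A/(1-\beta)})$, where $A$ is an absolute constant. This is optimal up to the value of $A$. For data in $\bigcap_{\beta<1}H^\beta$ we determine exactly which moduli of continuity are propagated. The loss of all Sobolev regularity is also generic in a space that differs from the critical space $H^1$ by a power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equations
\begin{equation}\label{Euler}
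\p_t v+(v\cdot\nabla)v+\nabla P=0,\qquad \dv v=0
\end{equation}
in $\D\times\R$, where $\D$ is the plane $\R^2$ or the torus $\mathbb T^2$. On the torus the velocity $v$ is taken to have zero mean. The vorticity $\omega=\curl v$ satisfies
\begin{equation}\label{vorticity}
\p_t\omega+v[\omega]\cdot\nabla\omega=0,\qquad v[\omega]=K_\D*\omega .
\end{equation}
On the plane the Biot--Savart kernel is $K(x)=x^\perp/(2\pi|x|^2)$. On the torus it differs from $K$, near the origin, by a smooth function.

If $\omega_0\in H^\beta$ with $\beta>1$, the solution is global and keeps its regularity, see \cite{MB}. Bourgain and Li \cite{BL} proved that this fails at the critical index $\beta=1$, and Elgindi and Jeong \cite{EJ} found a different proof. For bounded vorticity the Sobolev index can only decrease gradually \cite{BC}. Jeong \cite{J} gave examples in which regularity is lost continuously in time, see also De Nitti, Meyer and Seis \cite{DMS}. For supercritical data in three dimensions we refer to Luo \cite{Lu} and to Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO}.

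More is known for a passive scalar, where the velocity can be chosen freely. Alberti, Crippa and Mazzucato \cite{ACM} showed that a Sobolev velocity field can destroy all fractional regularity at once. Regularity of logarithmic order always survives, by the work of Crippa and De Lellis \cite{CD} and of Bru\`e and Nguyen \cite{BN}. Ciampa, Crippa and Spirito \cite{CCS} proved such a propagation result for \eqref{vorticity} with unbounded vorticity.

The work closest to ours is that of C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO}. For each $\beta\in(0,1)$ they constructed a datum $\omega_0\in H^\beta(\R^2)$ whose solution, unique in a class of classical solutions, satisfies
\[
\omega(t)\notin H^{\beta'}(\R^2)\qquad\text{for all } t>0\text{ and }\beta'>\frac{(2-\beta)\beta}{2-\beta^2}.
\]
Their solution is made of pieces placed farther and farther apart. It is $C^1$ on compact sets, so the loss takes place at spatial infinity.

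We strengthen this result in three ways. The regularity drops to the logarithmic scale, it drops in every open set, and this happens for generic data. The last two points require a mechanism that works inside an arbitrary smooth flow, with no symmetry. Generic statements of other kinds were proved by Alazard and Said \cite{AS}, on growth as $t\to\infty$, and by Galeati \cite{G}, on existence and uniqueness in the energy space.

\subsection{Main results}

We measure regularity in an open ball $B$ by
\[
\Delta_B(f,r):=\sup_{|h|\le r}\|f(\cdot+h)-f\|_{L^1(B)} .
\]
If $f\in W^{s,p}$ near $\overline B$ for some $s\in(0,1)$ and $p\ge1$, then $\Delta_B(f,r)=O(r^s)$. A \emph{smooth solution} is a solution of \eqref{vorticity} whose initial vorticity lies in $C_c^\infty(\D)$ and has zero mean. Our first result produces exponentially small scales near any such solution, at a polynomial cost.

\begin{thm}[Norm inflation near any smooth solution]\label{inflation}
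There is an absolute constant $a\geq1$ with the following property. Let $\ob$ be a smooth solution such that $\ob(\cdot,0)$ is constant near a point $x_0$. Let $X(t)$ be the trajectory of $x_0$ under its flow, and let $\tau\in\N$. For every sufficiently large integer $N$ there is $\zeta_0\in C_c^\infty(B(0,N^{16}))$, of zero mean, with
\begin{equation}\label{zetabound}
\|\zeta_0\|_{H^1(\R^2)}+\|\zeta_0\|_{\dot H^{-1}(\R^2)}\le N^a,
\end{equation}
such that for every $\lambda\ge N^a$ the solution with initial condition $\ob(x,0)+\zeta_0(\lambda(x-x_0))$ satisfies
\[
\Delta_{B(X(t),1/\lambda)}\big(\omega(t),\ee^{-N}\big)\ge\lambda^{-3}\qquad\text{for all }t\in[1/\tau,\tau].
\]
\end{thm}

We use three spaces of finite energy data. Let $\X^\beta:=H^\beta\cap\dot H^{-1}$, and let $\X^{1-}:=\bigcap_{\beta<1}\X^\beta$ with its Fr\'echet topology. Let $A:=7a$, and let $\X^1_{\log}$ be the space with norm
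\[
\big\|(1+|\xi|)\log^{-A}(\ee+|\xi|)\,\widehat\omega\big\|_{L^2}+\|\omega\|_{\dot H^{-1}} .
\]

\begin{thm}[Generic loss of regularity]\label{loss}
Let $(\X,m)$ be one of the following pairs.
\begin{enumerate}
\item[(a)] $\X=\X^\beta$ with $0<\beta<1$, and $m(r)=|\log r|^{-A/(1-\beta)}$.
\item[(b)] $\X=\X^{1-}$, and $m\colon(0,1)\to(0,\infty)$ is any nondecreasing function such that
\[
\liminf_{r\to0}|\log r|^\gamma m(r)=0\qquad\text{for every }\gamma>0 .
\]
\item[(c)] $\X=\X^1_{\log}$, and $m(r)=\exp(-|\log r|^{2/3})$.
\end{enumerate}
Then there is a dense $G_\delta$ set $\mathcal G\subset\X$ such that every $\omega_0\in\mathcal G$ generates exactly one admissible solution, and this solution satisfies
\begin{equation}\label{mainloss}
\limsup_{r\to0}\frac{\Delta_B(\omega(t),r)}{m(r)}=\infty\qquad\text{for every }t\ne0\text{ and every ball }B\subset\D .
\end{equation}
In particular, in cases {\rm(a)} and {\rm(c)}, $\omega(t)\notin W^{s,p}(B)$ for all $s>0$, $p\geq1$, $t\neq0$ and all balls $B$.
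\end{thm}

Uniqueness holds here in the whole energy class.

\begin{defn}\label{admissible}
An \emph{admissible solution} is a distributional solution $v$ of \eqref{Euler} that is weakly continuous from $\R$ to $L^2(\D)$ and satisfies $\|v(t)\|_{L^2}\le\|v(0)\|_{L^2}$ for all $t$.
\end{defn}

The following bound is a consequence of the theory in \cite{CD,BN}, compare \cite{CCS}. It applies to every limit of smooth solutions whose data converge in $\X^\beta$, and so to the solutions of Theorem~\ref{loss}.

\begin{prop}[The regularity that survives]\label{upper}
Let $0<\beta<1$ and $p=2/(1-\beta)$. Consider an admissible solution with $\omega_0\in\X^\beta$ and $\omega\in L^\infty_{\rm loc}(\R;L^p)$. Then, for every $t$ and every ball $B$,
\[
\Delta_B(\omega(t),r)=O\big(|\log r|^{-(1+\beta)/(1-\beta)}\big)\qquad\text{as }r\to0 .
\]
\end{prop}

Thus the exponent in (a) is optimal up to an absolute factor, uniformly in $\beta$. Part (b) is exactly optimal. Indeed, a modulus that is not covered by (b) is bounded below near $0$ by a multiple of some $|\log r|^{-\gamma}$, and then Proposition~\ref{upper} shows that it is propagated from all data in $\X^{1-}$.

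Two questions remain open. We do not determine the best exponent in (a): our constant $A$ is large, and we have not tried to reduce it. We also do not reach $H^1$ itself, from which (c) is separated by a power of the logarithm.

\subsection{Ideas of the proof}

In \cite{CMO} a radial vortex winds up a perturbation, and frequencies grow linearly in the number of turns. We also start from a vortex, but we interrupt the winding regularly by short pulses of strain. If $\alpha$ is the angle around the vortex and $u$ is a rescaled radial variable, one period is close to
\[
\alpha\mapsto\alpha-2u+\text{const},\qquad u\mapsto u+cN^4\sin(2\alpha+\text{const}).
\]
This is Chirikov's standard map \cite{Ch} with a large parameter. We need only $O(N)$ iterations, so most particles never meet the thin strips where the map fails to expand. This kind of argument is well known in dynamics, see for example \cite{Bl}. A weak patch of vorticity, which we call the tracer, is thereby mixed to scales below $\ee^{-N}$.

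Stirring by point vortices goes back to Aref \cite{Ar}. In our case no force is available, so the fluid itself has to make the pulses. They come from a stream of fast vortex dipoles, each of which passes the central vortex once. At small scales the background flow is linear, and the dipoles can be aimed explicitly. The phases of the pulses play no role, which is why the background can be arbitrary.

The point vortices must be replaced by smooth ones. The classical argument of Marchioro and Pulvirenti \cite{MP} needs a radius that is exponentially small in the strain, and this would cost more than the mixing gains. We show that a polynomially small radius suffices, by combining their iteration with energy conservation and rearrangement. The use of the energy for this purpose goes back to Turkington \cite{T}, and Meyer \cite{Me} used it to obtain confinement for polynomially long times.

Finally, we insert copies of the construction along many trajectories and apply Baire's theorem. Uniqueness comes from weak--strong stability, as in \cite{G}.

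\subsection{Outline of the paper}

Section~\ref{prel} lists the standard facts that we need. Section~\ref{estimates} contains the proof of Proposition~\ref{upper} and the confinement lemma. We prove Theorem~\ref{inflation} in Section~\ref{growth} and Theorem~\ref{loss} in Section~\ref{gluing}.

\section{Notation and preliminaries}\label{prel}

We identify $\R^2$ with $\mathbb C$, so that $x^\perp=ix$ and $2\pi K(x)=i/\bar x$. We write $f\lec g$ for $f\le Cg$, and $f\sim g$ if $f\lec g\lec f$. The Hardy--Littlewood maximal function of $f$ is $Mf$. On the plane we use the classical bounds (see \cite{MB})
\begin{align}
\|v[f]\|_{L^\infty}&\lec\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2},\label{vsup}\\
\|v[f]\|_{C^1}&\lec\|f\|_{L^\infty}\log\Big(\ee+\frac{\|\nabla f\|_{L^\infty}}{\|f\|_{L^\infty}}\Big)\quad\text{if }\supp f\subset B(0,2).\label{vC1}
\end{align}

If $v$ is admissible and $\tilde v$ is the velocity of a smooth solution, weak--strong stability \cite[Section~4.4]{Li} gives
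\begin{equation}\label{ws}
\|v(t)-\tilde v(t)\|_{L^2}\le\|v(0)-\tilde v(0)\|_{L^2}\exp\Big|\int_0^t\|\nabla\tilde v\|_{L^\infty}\Big| .
\end{equation}

Riesz's rearrangement inequality \cite[Theorem~3.7]{LL} implies the following. If $k\geq0$ is radial and nonincreasing, then $\iint k(x-x')f(x)f(x')\dd x\dd x'$ does not decrease when $f\ge0$ is replaced by its radial nonincreasing rearrangement.

We also use a consequence of Duhamel's formula. Suppose that the propagators of a linear system of ODEs, between any two times of an interval, have norm at most $\Lambda$. If a matrix $E(t)$ with $\Lambda\int|E|\le1/2$ is added to the coefficients, then
\begin{equation}\label{duhamel}
\text{each propagator changes by at most }2\Lambda^2\textstyle\int|E| .
\end{equation}

\section{Velocity and vorticity estimates}\label{estimates}

\subsection{The logarithmic modulus of continuity}

\begin{proof}[Proof of Proposition~\ref{upper}]
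The velocity is bounded and $\nabla v\in L^p$, locally uniformly in time. By DiPerna and Lions \cite{DL}, $\omega(t)=\omega_0\circ Y$, where the inverse flow map $Y$ preserves measure. By \cite{CD,BN} there is $g\in L^p$ such that, outside a null set,
\[
|Y(x)-Y(x')|\le|x-x'|\,\ee^{g(x)+g(x')} .
\]
Let $P_j$, $j\ge0$, be the inhomogeneous Littlewood--Paley projections. Then
\[
|P_jf(x)-P_jf(x')|\lec\min(1,2^j|x-x'|)\big(MP_jf(x)+MP_jf(x')\big).
\]
Summing in $j$ gives, outside a null set,
\[
|\omega_0(x)-\omega_0(x')|\le C_\beta|x-x'|^\beta(F(x)+F(x')),\qquad F:=\sup_j2^{j\beta}MP_j\omega_0\in L^2 .
\]
Let $|h|\le r<1$ and $E:=\{g>\frac14|\log r|\}$, so that $|E|=O(|\log r|^{-p})$. If $x,x+h\notin E$, then $|Y(x+h)-Y(x)|\le r^{1/2}$. By H\"older's inequality,
\[
\Delta_B(\omega(t),r)\le 2C_\beta r^{\beta/2}|B|^{1/2}\|F\|_{L^2}+2\|\omega_0\|_{L^p}(2|E|)^{1-1/p}.
\]
The claim follows, since $p-1=(1+\beta)/(1-\beta)$.
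\end{proof}

\subsection{Confinement of a vortex in a strong external field}

Fix a radial nonincreasing function $\phi\in C_c^\infty(B(0,1))$ with $\phi\geq0$ and $\int\phi=1$. In this subsection we work on the plane, and constants depend only on $\phi$.

\begin{lemma}\label{confine}
Let $L$ be sufficiently large, $\rho=L^{-100}$, $L^{-1}\le|\gamma|\le L$ and $t_*\le L$. Let $F$ be smooth and divergence free, and let $\mu$ solve
\[
\p_t\mu+(2\pi\gamma\,v[\mu]+F)\cdot\nabla\mu=0\qquad\text{on }[0,t_*],
\]
where $\mu(0)$ is a translate of $\rho^{-2}\phi(\cdot/\rho)$. Let $z(t):=\int x\mu(x,t)\dd x$. Suppose that, for $t\le t_*$, the closed ball $\overline B(z(t),\rho^{1/5})$ contains $\supp\mu(t)$, and that on this ball
\[
|F|+|\nabla F|+|\nabla^2F|+|\p_t\nabla F|\le L .
\]
Then $\supp\mu(t)\subset B(z(t),\frac12\rho^{1/5})$ for $t\le t_*$.
\end{lemma}

\begin{proof}
Since $K$ is odd, $\dot z=\int F\mu$. We use coordinates centred at $z(t)$, and set $I(t):=\int|x|^2\mu$ and $I_*:=\sup_{t\le t_*}I$. Define
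\[
\psi:=\log|\cdot|*\mu,\qquad\gamma\nabla^\perp\Phi(x):=F(z+x)-F(z),\quad\Phi(0):=0,\qquad U:=F(z)-\dot z .
\]
Then $\mu$ is transported by $\gamma\nabla^\perp(\psi+\Phi)+U$. For $|x|\le\rho^{1/5}$, Taylor's formula gives
\[
|\Phi|+|\p_t\Phi|\lec L^3|x|^2,\qquad|\nabla\Phi|\lec L^2|x|,\qquad|\nabla^2\Phi|\lec L^2,\qquad|U|\lec LI .
\]

We first bound $I$. As $\int\mu\nabla\psi=0$,
\[
\frac{\mathrm d}{\mathrm dt}\int\Big(\frac12\psi+\Phi\Big)\mu=\int(\p_t\Phi+U\cdot\nabla\Phi)\mu=O(L^3I).
\]
Hence $\int\psi\mu$ differs from its initial value by $O(L^4I_*)$. We write
\[
\log|x|=\log(2\rho)+\log^+\frac{|x|}{2\rho}-\log^+\frac{2\rho}{|x|}.
\]
The contribution of the first term to $\int\psi\mu$ is constant in time. That of the second term vanishes at $t=0$. That of the third term is smallest at $t=0$, by Riesz's inequality, because $\mu(t)$ is a rearrangement of $\mu(0)$. Therefore
\[
\iint\log^+\frac{|x-x'|}{2\rho}\,\mu(x)\mu(x')\dd x\dd x'\lec L^4I_* .
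\]
Now $2I=\iint|x-x'|^2\mu(x)\mu(x')$. Splitting this integral at $|x-x'|=4\rho$ gives $I_*\lec\rho^2+\rho^{2/5}L^4I_*$. Since $\rho^{2/5}L^4=L^{-36}$, we obtain
\begin{equation}\label{inertia}
I_*\lec\rho^2 .
\end{equation}

Next we estimate $Q(r):=\sup_{t\le t_*}\int_{|x|>r}\mu$. By \eqref{inertia}, $Q(r)\lec\rho^2r^{-2}$. Let $\rho^{1/4}\le r\le r_*:=5^4\rho^{1/4}$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is generated by the part of $\mu$ in $\{|x|\le r\}$. Taylor's formula, $\int x\mu=0$ and \eqref{inertia} give
\[
|\nabla(\psi_1-\log|x|)|\lec\rho^2r^{-3}\qquad\text{for }|x|\ge2r .
\]
Set $H:=\log|x|+\Phi$. On $\{|x|\le\rho^{1/5}\}$ we have $|\Phi|\le1/10$, $|\nabla H|\lec|x|^{-1}$ and $|\nabla^2H|\lec|x|^{-2}$. Since $\nabla^\perp H\cdot\nabla H=0$, the material derivative of $H$ is
\begin{equation}\label{DtH}
D_tH=\gamma\nabla^\perp\psi_2\cdot\nabla H+O\big(L^3|x|^2+L\rho^2r^{-4}\big)\qquad\text{for }|x|\ge2r .
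\end{equation}
Let $\varphi$ be a smooth nondecreasing function of $H-\log r$ that equals $0$ below $\log3$ and $1$ above $\log4$. Then $\varphi=0$ for $|x|\le2r$, $\varphi=1$ for $|x|\ge5r$, and $|\nabla^2\varphi|\lec r^{-2}$. By the oddness of $K$,
\[
\int\mu\nabla^\perp\psi_2\cdot\nabla\varphi=\pi\iint_{|x|,|x'|>r}K(x-x')\cdot(\nabla\varphi(x)-\nabla\varphi(x'))\mu(x)\mu(x')=O\big(r^{-2}Q(r)^2\big).
\]
Together with \eqref{DtH}, this shows that $\frac{\mathrm d}{\mathrm dt}\int\varphi\mu\lec(L^3r^2+L\rho^2r^{-4})Q(r)$. Since $\int\varphi\mu=0$ at $t=0$, we get
\[
Q(5r)\lec L^4\rho^{1/2}Q(r).
\]
We apply this four times, starting from $Q(\rho^{1/4})\lec\rho^{3/2}$, and find $Q(r_*)\lec L^{16}\rho^{7/2}$.

Finally take $r=r_*$. By \eqref{vsup}, $|\nabla\psi_2|\lec L^8\rho^{3/4}$. So \eqref{DtH} gives $|D_tH|\lec L^9\rho^{1/2}+L^3\rho^{2/5}\lec L^{-37}$ for $|x|\ge2r_*$. Thus $H$ changes by less than $1/10$ while a particle of $\supp\mu$ is in this region. Such a particle cannot reach $|x|=3r_*$, and $3r_*<\frac12\rho^{1/5}$.
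\end{proof}

\section{Initial conditions and growth for smooth solutions}\label{growth}

In this section we prove Theorem~\ref{inflation}. Implicit constants may depend on $\ob$, $x_0$ and $\tau$, but not on $N$ or $\lambda$, and $N$ is large. We set
\begin{equation}\label{param}
V:=N^{15},\quad\delta:=N^{-5},\quad\varepsilon:=N^{-30},\quad L:=N^{150},\quad\rho:=L^{-100},
\end{equation}
and define $a$ by $N^a=\rho^{-4}$. In the variable $z=\lambda(x-X(t))$, the dipoles will have speed about $V$ and width about $\delta$. The tracer will lie at distance about $\varepsilon$ from the central vortex.

Let $\vb:=v[\ob]$ and $S(t):=\nabla\vb(X(t),t)$. This matrix has zero trace, so in complex notation $Sz=i\Omega z+\sigma_0(t)\bar z$, where $\Omega=\ob(x_0,0)/2$ and $\sigma_0$ is smooth. Define $q$ and $\nu$ by
\[
\dot q=Sq,\qquad q(0)=1,\qquad\nu:=-i/\bar q .
\]
Then $|q|\sim|\nu|\sim1$ on $[0,\tau]$. For $j=1,\dots,\tau N$ let $t_j:=j/N$. The intended path $Y_j$ of the $j$-th dipole is given by
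\[
\dot Y_j=SY_j+V\nu,\qquad Y_j(t_j)=-i\nu(t_j).
\]
Duhamel's formula gives $|Y_j|\lec1+V|t-t_j|$, and integrating the equation then gives
\begin{equation}\label{Ylocal}
Y_j(t)=\nu(t_j)\big(V(t-t_j)-i\big)\big(1+O(|t-t_j|)\big).
\end{equation}
As $S$ has zero trace, $\frac{\mathrm d}{\mathrm dt}\im(\bar qY_j)=V\im(\bar q\nu)=-V$. Hence $\im(\bar qY_j)=-V(t-t_j)$. Using this identity, and \eqref{Ylocal} when $V|t-t_j|\le1$, we find
\begin{equation}\label{Ysep}
|Y_j(t)|\sim1+V|t-t_j|,\qquad|Y_j(t)-Y_l(t)|\gec V|j-l|/N\qquad\text{on }[0,\tau].
\end{equation}

A \emph{vortex of strength $\gamma$ at $z_*$} is the function $2\pi\gamma\rho^{-2}\phi((z-z_*)/\rho)$. We let $\zeta_0(z)$ be the sum of the following pieces:
\begin{itemize}
\item the central vortex, of strength $V\varepsilon^2$, at $0$;
\item a vortex of strength $-V\varepsilon^2$ at $1/N$, which only serves to cancel the mean;
\item for each $j$, a dipole made of two vortices of strengths $\pm V\delta$ at $Y_j(0)\pm\delta/2$;
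\item the tracer $\theta_0(z/\varepsilon)$, where
\[
\theta_0(\ee^{w+i\alpha}):=N^{-31}\alpha\,\chi(\alpha)\chi(N^8w),\qquad w\in\R,\ |\alpha|\le\pi,
\]
and $\chi\in C_c^\infty(-3,3)$ is even and equals $1$ on $[-2,2]$.
\end{itemize}
Then $\zeta_0$ has zero mean and is supported in a ball of radius $O(V)$ about $0$. Moreover $\|\zeta_0\|_{L^1}\lec N^{11}$ and $\|\zeta_0\|_{L^\infty}+\|\zeta_0\|_{H^1}\lec N^{11}\rho^{-2}$. Poincar\'e's inequality gives $\|\zeta_0\|_{\dot H^{-1}}\lec N^{16}\|\zeta_0\|_{L^2}$, so \eqref{zetabound} holds.

Let $\omega$ be the smooth solution in Theorem~\ref{inflation}. We transport each piece of the initial condition by the flow of $v[\omega]$, and write
\[
\omega=\oout+\oin,\qquad\oout(0)=\ob(0),\qquad\oin(x,t)=\zeta\big(\lambda(x-X(t)),t\big).
\]
In the variable $z$, let $z_0$, $\hat z_0$ and $z_j^\pm$ be the centres of mass of the vortices, in the order listed above. Put $Z_j:=(z_j^++z_j^-)/2$ and $d_j:=z_j^+-z_j^-$. We write the tracer as $\theta(y,t)$, where $y:=(z-z_0(t))/\varepsilon$. For functions of $z$ or $y$, $v[\,\cdot\,]$ denotes the planar Biot--Savart law in that variable.

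Fix a small $r_0>0$ such that $\ob(t)$ is constant on $B(X(t),4r_0)$ for $t\le\tau$. Let $t_*\le\tau$ be maximal such that the following hold on $[0,t_*]$:
\begin{enumerate}
\item[(H1)] $\oout(t)$ is constant on $B(X(t),2r_0)$;
\item[(H2)] each vortex is supported within distance $\rho^{1/5}$ of its centre;
\item[(H3)] $|z_0|$, $|\hat z_0-q/N|$, $|Z_j-Y_j|$ and $|d_j/\delta-q|$ are at most $N^{-8}$;
\item[(H4)] $\supp\theta\subset\{|\log|y||\le N^{-7}\}$ and $\|v[\theta]\|_{C^1}\le1/V$.
\end{enumerate}
These conditions hold at $t=0$ with room to spare. In Steps 1--3 we improve each of them on $[0,t_*]$, so that $t_*=\tau$ by continuity. By \eqref{Ysep} and (H2)--(H4), $\zeta$ is supported in $\{|z|\lec V\}$, and the supports of distinct pieces are at distance $\gec\varepsilon$ from each other.

\subsection{Step 1 - control of the background}

Let $\kappa:=\|\oin\|_{L^1}\lec N^{11}\lambda^{-2}$. Let $b$ be the product of $v[\oin]$ with a smooth cutoff that vanishes on $B(X(t),r_0)$ and equals $1$ outside $B(X(t),2r_0)$. Then $\|b\|_{C^7}\lec\kappa$. By (H1) we may replace $v[\oin]$ by $b$ in the equation for $\oout$. So $W:=\oout-\ob$ solves
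\[
\p_tW+(\vb+v[W]+b)\cdot\nabla W=-(v[W]+b)\cdot\nabla\ob,\qquad W(0)=0 .
\]
The support of $W$ has bounded area, and hence $\|v[W]\|_{L^\infty}+\|\nabla v[W]\|_{H^6}\lec\|W\|_{H^6}$. The usual energy estimate gives
\[
\frac{\mathrm d}{\mathrm dt}\|W\|_{H^6}\lec\|W\|_{H^6}+\|W\|_{H^6}^2+\kappa .
\]
Therefore $\|W\|_{H^6}+\|\p_tW\|_{H^5}\lec\kappa$. It follows that the flow of $\vb+v[W]+b$ is within $O(\kappa)$ of the flow of $\vb$. So $\supp\nabla\oout$ is within $O(\kappa)$ of $\supp\nabla\ob$, and (H1) holds with $3r_0$ in place of $2r_0$.

In the variable $z$, each piece of $\zeta$ is transported by
\begin{equation}\label{zfield}
v[\zeta]+S(t)z+R(z,t).
\end{equation}
Here, with $x=X(t)+z/\lambda$, the divergence free remainder is
\[
R=\lambda\big(\vb(x,t)-\vb(X(t),t)\big)-Sz+\lambda v[W](x,t)+\lambda\big((K_\D-K)*\oin\big)(x,t).
\]
On $B(0,N^{16})$ it satisfies
\begin{equation}\label{Rbound}
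\|R\|_{C^2}\lec N^{32}/\lambda+\lambda\kappa\le\rho,\qquad|\p_t\nabla R|\lec1 .
\end{equation}
For the time derivative of the last term of $R$ we used the transport equation for $\oin$ and the bound $\|v[\omega]\|_{L^\infty}\lec1$, which follows from \eqref{vsup} and $\lambda\ge\rho^{-4}$.

\subsection{Step 2 - localization and motion of the vortices}

For a piece $\zeta'$ of $\zeta$, let $F':=v[\zeta-\zeta']+Sz+R$ be the field exerted on it by everything else. Within distance $2\rho^{1/5}$ of $\supp\zeta'$ we have
\[
|F'|\lec N^{11}\varepsilon^{-1},\qquad|\nabla F'|+|\nabla^2F'|\lec N^{11}\varepsilon^{-3}.
\]
At a point $z$ whose distance from $\supp\zeta'$ is $\gec\varepsilon$,
\[
\p_t\nabla v[\zeta'](z)=-\int\nabla^2K(z-x)\,\big(v[\zeta'](x)+F'(x)\big)\,\zeta'(x)\dd x .
\]
If $\zeta'$ is the tracer, then $|v[\zeta']|\lec\varepsilon N^{-31}=N^{-61}$. If $\zeta'$ is a vortex, we symmetrize using the oddness of $K$, and the term containing $v[\zeta']$ is $O(\varepsilon^{-4}\|\zeta'\|_{L^1}^2)$. Summing over the pieces, we get $|\p_t\nabla F'|\lec N^{22}\varepsilon^{-4}=N^{142}$ near each vortex. So Lemma~\ref{confine} applies to each vortex, divided by $2\pi$ times its strength, and it improves (H2).

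We now replace each vortex of strength $\gamma$ and centre $z_*$ by the point vortex with velocity field $i\gamma/\overline{(z-z_*)}$. At distance $\gec\varepsilon$ from the vortices concerned, this changes the velocity and its gradient by at most $L\rho^{1/5}=L^{-19}$ in total. Also, a centre moves with the average of $F'$ over its vortex, which is within $L^{-19}$ of the value of $F'$ at the centre. Hence the centres obey the point vortex equations in the linear field $Sz$, with errors $O(L^{-19})$.

At points with $|z-Z_l|\gec1$, the $n$-th derivatives of the field of the $l$-th dipole are
\begin{equation}\label{dipolefield}
O\big(V\delta^2|z-Z_l|^{-2-n}\big),\qquad n=0,1,2 .
\end{equation}
By \eqref{Ysep}, the other dipoles produce near the $j$-th one a velocity $O(N^{-23})$ with gradient $O(N^{-37})$. The two weak vortices and the tracer produce there a velocity $O(N^{-45})$. The two vortices of the $j$-th dipole induce on each other the same velocity $-iV\delta/\bar d_j$. Thus
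\[
\dot d_j=Sd_j+O(\delta N^{-37}),\qquad\dot Z_j=SZ_j-iV\delta/\bar d_j+O(N^{-23}).
\]
Gronwall's inequality gives $|d_j/\delta-q|\lec N^{-37}$, and then $|Z_j-Y_j|\lec N^{-22}$. Both $z_0$ and $\hat z_0$ solve
\[
\dot z=Sz+O\Big(V\delta^2\sum_j(1+V|t-t_j|)^{-2}+N^{-44}\Big).
\]
The time integral of the error is $O(N\delta^2)=O(N^{-9})$, so $|z_0|+|\hat z_0-q/N|\lec N^{-9}$. This improves (H3).

\subsection{Step 3 - the flow around the central vortex}

The differential at $z_0$ of the field of all the point dipoles is $y\mapsto\sigma(t)\bar y$, where
\begin{equation}\label{sigma}
\bar\sigma=iV\delta\sum_j\big((z_0-z_j^+)^{-2}-(z_0-z_j^-)^{-2}\big)=-2iV\delta^2\sum_j\frac{q}{Y_j^3}\big(1+O(N^{-8})\big).
\end{equation}
In particular,
\begin{equation}\label{sigmabound}
|\sigma(t)|\lec V\delta^2\sum_j(1+V|t-t_j|)^{-3}.
\end{equation}
We subtract $\dot z_0$ from \eqref{zfield} and divide by $\varepsilon$. Particles in the annulus $\{1/2\le|y|\le2\}$ then move according to
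\begin{equation}\label{yeq}
\dot y=\frac{iV}{\bar y}+i\Omega y+(\sigma_0+\sigma)\bar y+\mathcal E(y,t),\qquad\|\mathcal E(t)\|_{C^1}\lec1/V .
\end{equation}
Indeed, the tracer contributes $O(1/V)$ to $\mathcal E$, by (H4). The Taylor remainder of the dipole field contributes $O(\varepsilon V\delta^2)=O(N^{-25})$, by \eqref{dipolefield}. The field of the vortex at $\hat z_0$ has gradient $O(N^{-43})$. The remaining errors are $O(L^{-19}/\varepsilon)$.

With $y=\ee^{w+i\alpha}$, equation \eqref{yeq} becomes
\[
\dot w+i\dot\alpha=iV\ee^{-2w}+i\Omega+(\sigma_0+\sigma)\ee^{-2i\alpha}+\mathcal E/y .
\]
We average out the background strain by replacing $w$ with
\[
J:=w+\frac{\ee^{2w}}{2V}\im(\sigma_0\ee^{-2i\alpha}).
\]
This change of variables is within $O(1/V)$ of the identity in $C^2$. When we differentiate the correction, the term $V\ee^{-2w}$ of $\dot\alpha$ produces $-\re(\sigma_0\ee^{-2i\alpha})$, which cancels the corresponding term of $\dot w$. So, for $|J|\le1/2$,
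\begin{equation}\label{Jeq}
\dot\alpha=V\ee^{-2J}+g(\alpha,J,t),\qquad\dot J=\re(\sigma\ee^{-2i\alpha})+V^{-1}f(\alpha,J,t),
\end{equation}
where $\|f(t)\|_{C^1}+\|g(t)\|_{C^1}\lec1+|\sigma(t)|$.

By \eqref{sigmabound}, $\int_0^{t_*}|\sigma|\lec N^{-9}$. Hence, along any trajectory that meets $\{|J|\le1/4\}$,
\begin{equation}\label{drift}
J\text{ varies by }O(N^{-9})\text{ on }[0,t_*].
\end{equation}
It follows that $\supp\theta\subset\{|w|\le4N^{-8}\}$. The field \eqref{yeq} has gradient $O(V)$, so $\|\nabla\theta\|_{L^\infty}\le\ee^{CV}$. Then \eqref{vC1} gives $\|v[\theta]\|_{C^1}\lec N^{-31}V=1/(NV)$. This improves (H4), and we conclude that $t_*=\tau$.

\subsection{Step 4 - exponentially small scales}

We now show that $\theta(t)$ oscillates at a tiny scale near most particles of the box $Q_0:=\{|\alpha|\le1,\ |w|\le N^{-8}\}$.

\begin{lemma}\label{expand}
There is a set $G\subset Q_0$ with $|G|\gec N^{-8}$ and the following property. If $t\in[1/\tau,\tau]$ and $y(\cdot)$ is a trajectory starting in $G$, then for some $0<r\le\ee^{-2N}$
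\[
\big|\{y'\in B(y(t),r):|\theta(y',t)-\theta(y(t),t)|\ge N^{-37}\}\big|\gec N^{-23}r^2 .
\]
\end{lemma}

\begin{proof}
Consider two trajectories $(\alpha,J)$ and $(\alpha',J')$ in $\{|J|\le2N^{-8}\}$, with the angles lifted to $\R$. Set
\[
s:=\alpha'-\alpha,\qquad u:=\frac VN(J'-J).
\]
By \eqref{Jeq} and the mean value theorem,
\begin{equation}\label{linear}
\frac{\mathrm d}{\mathrm dt}\binom su=\left[\begin{pmatrix}0&-2N\\k&0\end{pmatrix}+E\right]\binom su,\qquad k:=-\frac{2V}N\im\big(\bar\sigma\ee^{2i\tilde\alpha}\big),
\end{equation}
where $|E|\lec1+|\sigma|$ and $\tilde\alpha$ lies between $\alpha$ and $\alpha'$.

\emph{The propagators.} Let $t_j^\pm:=t_j\pm N^{-10}$ and $t_0^+:=0$. On a quiet interval $[t_j^+,t_{j+1}^-]$, \eqref{sigmabound} gives $\int|k|\lec N^{-6}$ and $\int|E|\lec1/N$. By \eqref{duhamel}, the backward propagator of \eqref{linear} across this interval is
\begin{equation}\label{twist}
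\begin{pmatrix}1&2\\0&1\end{pmatrix}+O(1/N),
\end{equation}
and all propagators within it are $O(1)$. On a pulse $[t_j^-,t_j^+]$ we have $\int|k|\lec N^4$ and $\int(N+|E|)\lec N^{-9}$. By \eqref{duhamel}, the propagator from $t'$ to $t''$ within a pulse is
\begin{equation}\label{kick}
\begin{pmatrix}1&0\\\int_{t'}^{t''}k&1\end{pmatrix}+O(1/N).
\end{equation}
Neither estimate requires $s$ to be small.

\emph{The strength of a pulse.} Let $j<\tau N$, and suppose that $|s|\le N^{-3}$ on the $j$-th pulse. Put $\ell:=V(t-t_j)$, so that $|\ell|\le N^5$ there. By \eqref{Jeq}, $\tilde\alpha=\alpha(t_j)+\ell+O(N^{-3})$. By \eqref{Ylocal}, \eqref{Ysep} and \eqref{sigma},
\[
\bar\sigma=-2iV\delta^2\,\frac{q(t_j)}{\nu(t_j)^3}\,\frac{1+O(N^{-8})}{(\ell-i)^3}.
\]
The residue theorem gives $\int_\R\ee^{2i\ell}(\ell-i)^{-3}\dd\ell=-4\pi i\ee^{-2}$, and the range $|\ell|>N^5$ contributes $O(N^{-10})$. Since $V\delta^2/N=N^4$, we obtain
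\begin{equation}\label{Gamma}
\int_{t_j^-}^{t_j^+}k\dd t=\Gamma_j+O(N),\qquad\Gamma_j:=N^4\im\big(c_j\ee^{2i\alpha(t_j)}\big),\qquad c_j:=\frac{16\pi\ee^{-2}q(t_j)}{\nu(t_j)^3}.
\end{equation}
Here $|c_j|\sim1$, and $\Gamma_j$ depends only on the first trajectory.

\emph{The good set.} Let $G$ be the set of points of $Q_0$ whose trajectories satisfy $|\Gamma_j|\ge N^2$ for all $1\le j<\tau N$. By \eqref{drift}, trajectories from $Q_0$ stay in $\{|J|\le\frac32N^{-8}\}$. At time $t_j$, the part of this annulus where $|\im(c_j\ee^{2i\alpha})|<N^{-2}$ has area $O(N^{-10})$. The flow preserves area, so $|Q_0\setminus G|\lec N^{-9}$. Hence $|G|\gec N^{-8}$.

\emph{Backward expansion.} Fix $t\in[1/\tau,\tau]$, and let the first trajectory start in $G$. Let $n$ be the largest index with $t_n^-\le t$, so that $n\ge N/\tau-1$. Put
\[
\eta:=N^{-5}\prod_{j=1}^{n-1}|2\Gamma_j|^{-1}\le N^{-5}N^{-2(n-1)} .
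\]
Write $(s_j,u_j)$ for the value of $(s,u)$ at time $t_j^-$. We consider all second trajectories with
\begin{equation}\label{rect}
\eta\le u_n\le2\eta,\qquad|s_n|\le\eta/N .
\end{equation}
They stay in $\{|J|\le2N^{-8}\}$, by \eqref{drift}.

Suppose that $1\le j<n$, $|s_{j+1}|\le|u_{j+1}|/N$ and $|u_{j+1}|\le N^{-4}$. By \eqref{twist},
\[
s(t_j^+)=2u_{j+1}(1+O(1/N)),\qquad u(t_j^+)=u_{j+1}(1+O(1/N)).
\]
By \eqref{kick}, $|s|\lec|u_{j+1}|$ throughout the $j$-th pulse, so \eqref{Gamma} applies. As $|\Gamma_j|\ge N^2$, we get
\[
u_j=-2\Gamma_ju_{j+1}(1+O(1/N)),\qquad|s_j|\lec N^{-2}|u_j| .
\]
There are at most $\tau N$ steps, so any product of the factors $1+O(1/N)$ is comparable to $1$. By downward induction on $j$, we have $|s_j|\le|u_j|/N$ and $|u_j|\lec N^{-5}$ for $1\le j\le n$, and $|u_1|\sim N^{-5}$. One more application of \eqref{twist} gives $|s(0)|\sim|u(0)|\sim N^{-5}$.

Thus both trajectories start in $\{|\alpha|\le2,\ |w|\le2N^{-8}\}$, where $\theta_0=N^{-31}\alpha$. The values of $\theta$ that they carry differ by $N^{-31}|s(0)|\ge N^{-37}$.

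The particles satisfying \eqref{rect} occupy an area comparable to $\eta^2/V$. Between $t_n^-$ and $t$ there is at most one pulse and one quiet interval. So at time $t$ these particles lie in $B(y(t),r)$ with $r:=CN^4\eta$. Finally $\eta^2/V\sim N^{-23}r^2$, and $r\le\ee^{-2N}$ because $n\ge N/\tau-1$.
\end{proof}

We can now finish the proof of Theorem~\ref{inflation}. Fix $t\in[1/\tau,\tau]$. Let $\tilde\theta$ be the convolution of $\theta(t)$ with $\ee^{2N}\phi(\ee^N\cdot)$, and let $\vartheta:=\theta(t)-\tilde\theta$. Since $|\nabla\tilde\theta|\le\ee^N$, the function $\tilde\theta$ varies by at most $2\ee^{-N}$ on the balls of Lemma~\ref{expand}. Hence
\[
|\vartheta(y(t))|+|\vartheta(y')|\ge\tfrac12N^{-37}
\]
for all $y'$ in the set of that lemma. As $|\vartheta|\le M\vartheta$, this gives $M\vartheta(y(t))\gec N^{-60}$ whenever $y(0)\in G$. These points $y(t)$ fill an area $\gec N^{-8}$. By the weak $(1,1)$ bound for $M$,
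\[
N^{-68}\lec\|\vartheta\|_{L^1}\le\sup_{|h|\le\ee^{-N}}\|\theta(\cdot+h,t)-\theta(\cdot,t)\|_{L^1}.
\]
On $\{1/2\le|y|\le2\}$ the vorticity $\omega$ equals $\theta$ plus a constant. This annulus lies inside $B(X(t),1/\lambda)$, and $\theta$ is supported well inside it. Returning to the variable $x$ multiplies lengths by $\varepsilon/\lambda<1$. Therefore
\[
\Delta_{B(X(t),1/\lambda)}(\omega(t),\ee^{-N})\gec(\varepsilon/\lambda)^2N^{-68}=N^{-128}\lambda^{-2}.
\]
For large $N$ this gives the lower bound $\lambda^{-3}$, because $\lambda\ge N^a$. Theorem~\ref{inflation} is proved.\qed

\section{Gluing: generic loss of regularity}\label{gluing}

In this section we prove Theorem~\ref{loss}. We first choose the parameters in Theorem~\ref{inflation}. Let $\zeta^\lambda:=\zeta_0(\lambda(\cdot-x_0))$. By \eqref{zetabound},
\[
\|\zeta^\lambda\|_{L^2}+\|\zeta^\lambda\|_{\dot H^{-1}}\lec N^a/\lambda,\qquad\|\nabla\zeta^\lambda\|_{L^2}\le N^a .
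\]
By interpolation, and by splitting the frequencies at $|\xi|=\lambda^{1/2}$, we get
\[
\|\zeta^\lambda\|_{\X^\beta}\lec N^a\lambda^{\beta-1},\qquad\|\zeta^\lambda\|_{\X^1_{\log}}\lec N^a(\log\lambda)^{-A}.
\]
In case (a) we take $\lambda=N^{2a/(1-\beta)}$, and in case (c) we take $\lambda=\ee^{\sqrt N}$. In case (b), the assumptions on $m$ provide, for each $j\ge a$, an integer $N\geq j$ with $m(\ee^{-N})\le N^{-4j}$, and we take $\lambda=N^j$. Recall that $A=7a$. In each case we obtain a sequence of pairs $(N,\lambda)$, with $N\to\infty$ and eventually $\lambda\geq N^a$, along which
\begin{equation}\label{scales}
\zeta^\lambda\to0\ \text{ in }\X\qquad\text{and}\qquad\frac{\lambda^{-3}}{m(\ee^{-N})}\to\infty .
\end{equation}

For a ball $B$ and $k\in\N$, let
\[
\mathcal O_{B,k}:=\{v\in L^2(\D):\Delta_B(\curl v,r)>k\,m(r)\text{ for some }r<1/k\}.
\]
Here the $L^1(B)$ norm of a distribution means the supremum of its pairings with functions in $C_c^\infty(B)$ that are bounded by $1$. This quantity is lower semicontinuous, so $\mathcal O_{B,k}$ is open in $L^2$. Let $B_1,B_2,\dots$ be the balls with rational centres and radii. Let $\mathcal S_k$ be the set of initial vorticities of smooth solutions such that
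\begin{equation}\label{Pk}
v(t)\in\mathcal O_{B_l,k}\qquad\text{for all }l\le k\text{ and }1/k\le|t|\le k .
\end{equation}

\begin{lemma}\label{dense}
The set $\mathcal S_k$ is dense in $\X$.
\end{lemma}

\begin{proof}
Data of smooth solutions are dense in $\X$, so we start from one of them. For each $l$ and $t$ as in \eqref{Pk}, some trajectory of this solution is in $B_l$ at time $t$, and hence at nearby times. By compactness, the pairs $(B_l,t)$ in \eqref{Pk} are covered by finitely many triples $(B,I,x_0)$ of the following kind: $I$ is a compact interval contained in $[1/k,k]$ or in $[-k,-1/k]$, and
\begin{equation}\label{traj}
\text{the trajectory of }x_0\text{ lies in }B\text{ for all }t\in I .
\end{equation}
We have to arrange, for each triple, that
\begin{equation}\label{goal}
v(t)\in\mathcal O_{B,k}\qquad\text{for all }t\in I .
\end{equation}

Both \eqref{traj} and \eqref{goal} persist under smooth perturbations of the datum that are small enough in $\X$. For \eqref{goal} this follows from \eqref{ws}, since $\{v(t):t\in I\}$ is compact in $L^2$. For \eqref{traj}, note that $\X$ embeds in $L^p$ for some $p>2$, and that the $L^p$ norm of the vorticity is conserved. Interpolating with \eqref{ws}, we see that the perturbed velocity is uniformly close to the unperturbed one on $\D\times[-k,k]$. The latter is Lipschitz, so the trajectories are close as well.

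We can therefore treat the triples one at a time. It suffices to obtain \eqref{goal} from \eqref{traj}, for a single triple, by an arbitrarily small perturbation. By the symmetry $\omega(t)\mapsto-\omega(-t)$ we may assume that $I\subset[1/k,k]$.

We first make the datum constant near $x_0$. To do so we add $\chi(|x-x_0|/r)(\omega_0(x_0)-\omega_0(x))$, and restore the zero mean with a multiple of a fixed bump supported away from $x_0$. This perturbation tends to $0$ in $H^1\cap\dot H^{-1}$ as $r\to0$. Then we apply Theorem~\ref{inflation} with $\tau=k$ and with $(N,\lambda)$ far along the sequence in \eqref{scales}. Since $B(X(t),1/\lambda)\subset B$ for $t\in I$, we obtain \eqref{goal}.
\end{proof}

Fix a complete metric that defines the topology of $\X$. Let $\tilde\omega_0\in\mathcal S_k$, and let $\tilde v$ be the velocity of the corresponding solution. By \eqref{ws} and the openness of the sets $\mathcal O_{B,k}$, there is an open ball $U_k(\tilde\omega_0)\subset\X$, centred at $\tilde\omega_0$ and of radius at most $1/k$, with the following property. Every admissible solution $v$ with initial vorticity in this ball satisfies \eqref{Pk} and
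\begin{equation}\label{close}
\|v(t)-\tilde v(t)\|_{L^2}\le1/k\qquad\text{for }|t|\le k .
\end{equation}
By Lemma~\ref{dense} and Baire's theorem,
\[
\mathcal G:=\bigcap_{k\ge1}\ \bigcup_{\tilde\omega_0\in\mathcal S_k}U_k(\tilde\omega_0)
\]
is a dense $G_\delta$ subset of $\X$.

Let $\omega_0\in\mathcal G$. Choose $\omega_0^k\in\mathcal S_k$ with $\omega_0\in U_k(\omega_0^k)$, and let $v^k$ be the velocities of the corresponding smooth solutions. Then $\omega_0^k\to\omega_0$ in $\X$. In particular, for each $k$ we have $\omega_0^l\in U_k(\omega_0^k)$ for all large $l$. By \eqref{close}, the sequence $(v^l)$ is Cauchy in $L^2$, locally uniformly in time. Its limit solves \eqref{Euler} and conserves energy, so it is an admissible solution with initial vorticity $\omega_0$. Its vorticity inherits the $L^p$ bounds of the approximations.

Any two admissible solutions with this datum are within $2/k$ of each other in $L^2$ on $[-k,k]$, for every $k$. Hence they coincide.

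Finally, this solution satisfies \eqref{Pk} for every $k$. Let $t\neq0$, and let $B$ be a ball. Then $B$ contains some $B_l$. So for every large $k$ there is $r<1/k$ with $\Delta_B(\omega(t),r)>k\,m(r)$. This is \eqref{mainloss}. In cases (a) and (c) we have $r^s=o(m(r))$ for every $s>0$, which gives the last claim of Theorem~\ref{loss}.\qed

\end{document}
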